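\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newenvironment{proof}{\par\noindent{\sl Proof}\ }{\ $\diamondsuit$\par\medskip}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
\begin{document}
\title{On Galois Groups of Zeta Functions\\ over a Fixed Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that over every finite field of odd order there are hyperelliptic curves of arbitrarily large genus whose zeta function has a numerator with the largest possible Galois group. This gives, for each odd $q$, an infinite family of quadratic L-functions over $\F_q(T)$ whose zeros are jointly linearly independent.
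\end{abstract}

Let $C$ be a curve of genus $g$ over $\F_q$. The inverse roots of the numerator of its zeta function come in pairs $\{\alpha,q/\alpha\}$, so the Galois group of this numerator is contained in $W_{2g}=\{\pm1\}^g\rtimes\mathfrak S_g$. We ask whether it can be all of $W_{2g}$ when $q$ is fixed and $g$ is arbitrarily large.

For $g$ fixed and $q$ growing, Chavdarov \cite{CHV} proved that the group is $W_{2g}$ for almost all members of a family with large monodromy. Kowalski made this quantitative \cite{KO1} and deduced the linear independence of the zeros \cite{KO2}. These methods need $q$ to be large in terms of $g$, and the case of a fixed field is explicitly left aside in \cite{KO1}. In that case, Aubry and Blache \cite{AB} found infinitely many real quadratic function fields whose numerator has simple roots, and they obtained irreducibility conditionally. Recently Koymans, Pagano and Shusterman \cite{KPS} proved, for $q\equiv1\pmod 8$, that almost no imaginary quadratic L-function vanishes at the central point, and Shen \cite{SHE} extended this to all odd $q$. To our knowledge, curves of unbounded genus with group $W_{2g}$ were not known over any finite field.

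We show that they exist over every finite field of odd order (Theorem \ref{main}). They correspond to real quadratic function fields, and their genera include all $g\equiv 2\pmod 3$ of the form $g=re+3$, where $e$ is a power of $2$, $r$ is odd and $c_q\le r\le e/c_q$ for a constant $c_q$. As a consequence, the linear independence hypothesis holds for an infinite family of quadratic characters of $\F_q(T)$, with $q$ fixed (Corollary \ref{LI}).

The proof uses only the prime $2$. We arrange that the numerator has three irreducible factors over $\Q_2$, a large one and two of degrees $2$ and $4$. The large one is controlled by a refinement of R\'edei's matrix \cite{RED}. Group theory then reduces the problem to showing that neither small factor, nor their product, has rational coefficients. For this we prove that their traces take many $2$-adic values. Here we borrow Smith's idea of summing over a cube of quadratic twists \cite{SMI}, together with the repeated use of the Cauchy--Schwarz inequality, due to Koymans and Smith and applied to function fields in \cite{KPS,SHE}.

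\section{Notations}

We fix an odd prime power $q$, on which implied constants may depend. Set $k=\F_q(T)$. A prime is a monic irreducible element of $\F_q[T]$. We write:

\noindent - $\cG$ for the absolute Galois group of $k$, $\deg:\cG\to\widehat\Z$ for its action on constants, and $\overline\cG$ for the kernel of $\deg$;

\noindent - $\Fr_v$ for an arithmetic Frobenius element at a place $v$, and $\sigma_\infty$ for a fixed one at infinity;

\noindent - $\epsilon_h:\cG\to\F_2$ for the character of $k(\sqrt h)$, and $\chi_h=(-1)^{\epsilon_h}$.

\noindent If $h$ is monic of even degree, $\epsilon_h$ is trivial at infinity. For distinct primes $P,Q$ with $\deg P$ even, quadratic reciprocity gives $\epsilon_P(\Fr_Q)=\epsilon_Q(\Fr_P)$.

Let $f$ be monic and squarefree of degree $2g+2$, and let $J$ be the Jacobian of the curve $y^2=f(T)$. Let $F_f\in\Z[X]$ be the characteristic polynomial of the Frobenius $\varphi$ on the Tate module $T_2J$. It is the reciprocal of the numerator of the zeta function. We denote its Galois group over $\Q$ by $\Gamma_f$. The group $J[2]$ consists of the sets of roots of $f$ of even size, modulo complements, and the Weil pairing is the parity of the intersection.

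Fix primes $Q_3,Q_5$ of degrees $3$ and $5$. Let $e\ge8$ be a power of $2$, let $d=2e$, and let $\cP$ be the set of primes of degree $d$. In sections 2 to 4 we take
\begin{equation}\label{shape}
f=Q_3Q_5P_1\cdots P_r,\qquad r\ge3,\quad P_1,\dots,P_r\in\cP\ \text{distinct}.
\end{equation}
Thus $g=re+3$. By the description of $J[2]$ and Hensel's lemma, $F_f=H_1H_3H_5$ with monic $H_i\in\Z_2[X]$ such that
$$H_1\equiv(X-1)^{rd},\qquad H_3\equiv\frac{X^3-1}{X-1},\qquad H_5\equiv\frac{X^5-1}{X-1}\pmod 2.$$
The factors $H_3,H_5$ are irreducible modulo $2$. The roots of each $H_i$ are permuted by $\alpha\mapsto q/\alpha$. For $n\in\{3,5\}$ let $t_n(f)\in\Z_2$ be the sum of the roots of $H_n$. For a non-empty $I\subset\{3,5\}$ set $t_I=\sum_{n\in I}t_n$.

Besides the standard Galois cohomology of local and global fields \cite{NSW}, we use the following results.

\smallskip
\noindent(W) (Weil) If $h\in\F_{q^d}[T]$ is squarefree and non-constant and $\lambda$ is the quadratic character of $\F_{q^d}$, then $|\sum_a\lambda(h(a))|\le q^{d/2}\deg h$.

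\smallskip
\noindent(C) (Chebotarev, \cite{FJ}, section 6.4) Let $K/k$ be finite Galois of genus $g_K$, and let $w$ be a class function on $\Gal(K/k)$ with $|w|\le1$. The sum of $w(\Fr_P)$ over the unramified primes of degree $d$ is $\overline w\,q^d/d+O((1+g_K)q^{d/2})$. Here $\overline w$ is the mean of $w$ on the elements which act on the constants of $K$ as the $q^d$th power, and the implied constant depends only on $[K:k]$.

\smallskip
\noindent(T) (\cite{SCH}, section 2) Let $D,D'$ be divisors of degree zero over $\F_{q^d}$, with $2D'=\mathrm{div}(h)$ and $h$ defined over $\F_{q^d}$. If $2z=[D]$ in $J$, the Weil pairing of $\varphi^dz-z$ and $[D']$ is trivial if and only if $h(D)$ is a square in $\F_{q^d}$. Here $h$ is first multiplied by a square so as to be a unit along $D$.

\smallskip
\noindent(F) (\cite{SGA}, XIII.2.12) The pro-$2$ fundamental group of the projective line over $\overline\F_q$ minus $N\ge1$ points is generated by one inertia generator for each point, the only relation being that their product is $1$. In particular it is free.

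\smallskip
\noindent(G) (\cite{CAM}, chapter 4) A $4$-transitive group of degree $g>24$ contains the alternating group. This depends on the classification of finite simple groups.

\section{R\'edei Matrices and the Large Factor}

For $c\in\F_{q^d}^*$, let $[c]\in\F_2$ be $0$ if $c$ is a square and $1$ otherwise. Then $[c^q]=[c]$, and $[c]=0$ for $c\in\F_q^*$. Choose a root $a_P\in\F_{q^d}$ of each $P\in\cP$.

Set $B=\F_2[u]/(u^4-1)=\F_2[u]/(u-1)^4$, and let $b\mapsto\overline b$ be the involution $u\mapsto u^{-1}$. For distinct $P,P'\in\cP$ we define elements of $B$ by
$$\langle P,P'\rangle=\sum_{l=0}^{d-1}[a_P^{q^l}-a_{P'}]\,u^l,\qquad s(P)=\sum_{l=1}^{d-1}[a_P^{q^l}-a_P]\,(u^l-1).$$
We have $\langle P',P\rangle=\overline{\langle P,P'\rangle}$. The element $s(P)$ is fixed by the involution and vanishes at $u=1$. It therefore lies in $(u-1)^2B$, which has four elements. It is made of spin symbols in the sense of \cite{FIMR}, and we will never have to evaluate it.

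The {\sl R\'edei matrix} of (\ref{shape}) is the $r\times r$ matrix $M$ over $B$ given by
$$M_{ij}=\langle P_i,P_j\rangle\ \ (i\ne j),\qquad M_{ii}=s(P_i)+[(Q_3Q_5)(a_{P_i})]+\sum_{j\ne i}M_{ij}(1).$$

\begin{lemma}\label{CH}
Let $\alpha\in\overline\Q_2$ be a root of $H_1$, and let $\Delta\in\Z[X,u]$ be a lift of $\det(X-M)$. Then $\nu=(\alpha^d-1)/2$ is integral, and $\Delta(\nu,\alpha)$ lies in the ideal $(2,(\alpha-1)^4)$ of the ring of integers of $\Q_2(\alpha)$.
\end{lemma}
\begin{proof}
Let $V$ be the kernel of $H_1(\varphi)$ in $T_2J$. It is a direct summand of rank $rd$. For a root $a$ of $P_1\cdots P_r$, let $x_a\in J[2]$ be the set formed by $a$ and the roots of $Q_3$. Define $x_a^*$ in the same way with $Q_5$. The pairing of $x_a$ and $x_b^*$ is non-trivial exactly when $a=b$, and $\varphi x_a=x_{a^q}$. So the $x_a$ form a basis of $V/2V$. Letting $u$ act as $\varphi$, this space is free over $\F_2[u]/(u^d-1)$ on the $x_{a_{P_i}}$. In particular $\varphi^d=1+2N$ on $V$, for an endomorphism $N$ commuting with $\varphi$, and $\nu$ is an eigenvalue of $N$.

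If $z\in V/4V\subset J[4]$ and $2z=x_a$, then $\varphi^dz-z=Nx_a$. We apply (T) to
$$D=(a,0)+\sum_{Q_3(c)=0}(c,0)-2D_\infty,\qquad h=(T-b)Q_5,$$
where $D_\infty$ is the polar divisor of $T$. We find that the coefficient of $x_b$ in $Nx_a$ is
$$[a-b]+[Q_5(a)]+[Q_3(b)].$$
When $a=b$, we evaluate $h/y^2$ at $(a,0)$, and $a-b$ is replaced by $f'(a)$.

Take $a=a_{P_j}$ and $b=a_{P_i}^{q^l}$, multiply by $u^l$ and sum over $l$. The last two terms do not depend on $l$, and $\sum_{l<d}u^l=0$ in $B$. Moreover $f'(a)=(f/P_j)(a)\prod_{l=1}^{d-1}(a-a^{q^l})$, and $[P_i(a)]=M_{ji}(1)$ for $i\ne j$. Hence the matrix of $N$ on $V/2V$ reduces to $M$ over $B$.

By the Cayley--Hamilton theorem, $\Delta(N,\varphi)\in2\,\mathrm{End}(V)+(\varphi-1)^4\Z[N,\varphi]$. Now apply this operator to an integral eigenvector of $\varphi$ for $\alpha$ which is not divisible by a uniformizer.
\end{proof}

We call a matrix $M$ over $B$ {\sl good} if
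$$\det(X-M)\equiv\Delta_0(X)+(u-1)^2\Delta_1(X)\pmod{(u-1)^3},$$
where $\Delta_0,\Delta_1\in\F_2[X]$, $\Delta_0$ is irreducible and $\Delta_1\ne0$. Note that $\deg\Delta_1<\deg\Delta_0=r$.

\begin{lemma}\label{matrix}
Let $r\ge3$. There is a symmetric $r\times r$ matrix $M^0$ over $\F_2$ with the following property. For all $s_1,\dots,s_r\in(u-1)^2B$, there is a good matrix $M$ with
$$M_{ji}=\overline{M_{ij}},\qquad M(1)=M^0,\qquad M_{ii}=M^0_{ii}+s_i.$$
\end{lemma}
\begin{proof}
The trace form of $\F_{2^r}/\F_2$ is non-degenerate and not alternating, so it has an orthonormal basis. In this basis, multiplication by a generator of the field has a symmetric matrix $M^0$, with irreducible characteristic polynomial.

Some off-diagonal entry of $M^0$ is zero. Otherwise, choosing $i\ne j$ with $M^0_{ii}=M^0_{jj}$, the sum of the $i$th and $j$th basis vectors would be an eigenvector. Say $M^0_{12}=0$.

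Let $M'=M^0+\mathrm{diag}(s_i)$. Let $M''$ be obtained from $M'$ by putting $1+u$ and $1+u^{-1}$ in positions $(1,2)$ and $(2,1)$. The sum and the product of these two elements both equal $u+u^{-1}$, which is $(u-1)^2$ modulo $(u-1)^3$. Thus
$$\det(X-M'')\equiv\det(X-M')+(u-1)^2(A_1+A_2)\pmod{(u-1)^3},$$
where $A_1$ is the $(1,2)$ cofactor of $X-M^0$ and $A_2$ is its principal minor on the indices $3,\dots,r$. The coefficient of $X^{r-2}$ is $M^0_{21}=0$ in $A_1$, and it is $1$ in $A_2$. So $A_1+A_2\ne0$, and one of $M',M''$ is good.
\end{proof}

\begin{proposition}\label{local}
Assume that the R\'edei matrix of $f$ is good. Let $\alpha$ be a root of $H_1$, and set $\beta=\alpha+q/\alpha$ and $E^+=\Q_2(\beta)$.

\noindent(1) $H_1$ is irreducible over $\Q_2$, and $E^+$ has ramification index $e$ and residue degree $r$.

\noindent(2) $\Gal(\overline\Q_2/\Q_2)$ acts on the $re$ conjugates of $\beta$ by even permutations.
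\end{proposition}
\begin{proof}
Set $E=\Q_2(\alpha)$ and $\pi=\alpha-1$. Normalize the valuation by $v(2)=1$, and lift $\Delta_0,\Delta_1$ to $\Z[X]$.

(1) By Lemma \ref{CH}, the residue of $\nu$ is a root of $\Delta_0$. So $\nu$ is a unit and the residue degree of $E$ is at least $r$. Since $\binom dj\equiv0\pmod4$ for $0<j<d$, $j\ne e$, we have
$$2\nu=\pi^d+\binom de\pi^e+4\pi z$$
with $z$ integral. Hence $v(\pi)=1/d$ and $[E:\Q_2]\ge rd$. So $H_1$ is irreducible, $E$ has residue degree $r$, and $\pi$ is a uniformizer. We also get $\pi^d/2\equiv\nu\pmod{\pi^e}$.

The field $E^+$ is the fixed field of the involution $\alpha\mapsto q/\alpha$ of $E$. It contains
$$\varpi=q+1-\beta=-\frac{\pi^2}{\alpha}\Big(1-\frac{q-1}{\pi}\Big).$$
Set $\mu=\varpi^e/2$. Since $\alpha^e\equiv1\pmod{\pi^e}$, we have $\mu\equiv\nu\pmod{\pi^e}$. So $E^+$ has residue degree $r$, its ramification index is $e$, and $\varpi$ is a uniformizer.

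(2) Lemma \ref{CH} gives $\Delta_0(\mu)\equiv-\pi^2\Delta_1(\nu)\pmod{\pi^3}$, and $\Delta_1(\nu)$ is a unit. Thus $v(\Delta_0(\mu))=v(\varpi)$. Let $U$ be the maximal unramified subfield of $E^+$, and write $\mu=\sum_{j<e}c_j\varpi^j$ with $c_j\in U$ integral. Then $v(\Delta_0(c_0))\ge1$, so $c_1$ must be a unit. The minimal polynomial of $\varpi$ over $U$ is $X^e-2\sum c_jX^j$, and its derivative at $\varpi$ has valuation $1$. The different of $E^+/U$ is therefore $(2)$.

Suppose that $U\subsetneq U'\subsetneq E^+$. Then $U'/U$ is totally and wildly ramified, so its different is divisible by $2$. The different of $E^+/U'$ is non-trivial, and we get a contradiction. So the Galois group of the normal closure of $E^+/U$ is primitive of degree $e$. Being solvable, it lies in the affine group of an $\F_2$-vector space with $e\ge8$ elements, and this group consists of even permutations. Hence $\mathrm{disc}(E^+/U)$ is a square. Modulo squares,
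$$\mathrm{disc}(E^+/\Q_2)=\mathrm{disc}(U/\Q_2)^e\,N_{U/\Q_2}\mathrm{disc}(E^+/U),$$
which proves (2).
\end{proof}

\section{A Criterion for Maximality}

\begin{proposition}\label{criterion}
Assume that the R\'edei matrix of $f$ is good, that $r$ is odd and that $g\equiv2\pmod3$. Assume also that none of the three numbers $t_I(f)$ is a rational integer of absolute value at most $6\sqrt q$. Then $\Gamma_f=W_{2g}$.
\end{proposition}
\begin{proof}
The polynomials $H_1,H_3,H_5$ are irreducible over $\Q_2$. If $F_f$ were reducible over $\Q$, one of $H_3$, $H_5$, $H_3H_5$ would lie in $\Z[X]$. Its roots would have absolute value $\sqrt q$, against the last hypothesis. So $F_f$ is irreducible, and the image $\overline\Gamma$ of $\Gamma_f$ in $\mathfrak S_g$ is transitive.

Number the pairs $\{\alpha,q/\alpha\}$ so that $1$ comes from $H_3$ and $2,3$ come from $H_5$. Let $\Omega$ be the set of the other pairs. The group $\Gal(\overline\Q_2/\Q_2)$ has orbits $\{1\}$, $\{2,3\}$ and $\Omega$. The subgroup fixing the unramified quadratic extension of $\Q_2$ fixes $1,2,3$. It is transitive on $\Omega$, because $E^+$ has odd residue degree. Thus the stabilizer $\overline\Gamma_{1,2,3}$ is transitive on $\Omega$.

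Suppose that $\overline\Gamma$ is not $2$-transitive. Then $\overline\Gamma_1$ has orbits $\{1\},\{2,3\},\Omega$. As only one of them has size two, the translates of the edge $\{1,2\}$ form a graph of valency two. It is a union of cycles of the same length, and this length is not $3$ since $3\nmid g$. The vertices at distance two from $1$ then form a $\overline\Gamma_1$-stable subset of $\Omega$ with one or two elements, which is impossible.

Suppose that $\overline\Gamma$ is not $3$-transitive. Then $\overline\Gamma_{1,2}$ fixes exactly the points $1,2,3$. So the fixed sets of the two-point stabilizers form a Steiner triple system on $g$ points. This forces $3\mid g(g-1)$, which is false.

Hence $\overline\Gamma$ is $3$-transitive, and therefore $4$-transitive. Since $g\ge27$, it contains the alternating group by (G). Let $\gamma\in\Gamma_f$ be a Frobenius element at $2$. It exchanges the pairs $2$ and $3$, and it is even on $\Omega$ by Proposition \ref{local}. So $\overline\Gamma=\mathfrak S_g$.

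The group $\Gamma_f\cap\{\pm1\}^g$ is stable under $\mathfrak S_g$ and contains the complex conjugation $-1$. As $g$ is odd, it is $\{\pm1\}^g$ or $\{\pm1\}$. Suppose that it is $\{\pm1\}$. On the subgroup of $\Gamma_f$ which preserves the pairs $1$ and $2$, the product of the first two signs is a character. It is trivial on $-1$, so it factors through $\mathfrak S_{g-2}$, and so it is trivial on $\gamma^2$. But $\gamma$ is a transposition on the roots of $H_3$ and a $4$-cycle on the roots of $H_5$. Thus $\gamma^2$ has sign $+1$ on the pair $1$ and sign $-1$ on the pair $2$, a contradiction.
\end{proof}

\section{Variation of the Small Factors}

Let $n\in\{3,5\}$ and let $\zeta\in\overline\Q_2$ be a primitive $n$th root of unity. Set $\cO=\Z_2[\zeta]$ and $\F=\cO/2\cO$. In a decomposition group at $Q_n$, fix a lift $\tau$ of a generator of tame inertia and a Frobenius element $\sigma$. Then $\sigma\tau=\tau^{q^n}\sigma$ modulo wild inertia.

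Let $G$ be a finite elementary abelian $2$-group. Let $\Lambda$ be $\cO[G]$ or $\F[G]$; it is a local ring, with maximal ideal $\mathfrak m$ and residue field $\F$. Given a character $\rho:\cG\to\Lambda^*$, a {\sl $\rho$-cocycle} is a continuous map $\Phi:\cG\to\Lambda$ with $\Phi(xy)=\Phi(x)+\rho(x)\Phi(y)$.

Let $\Sigma$ be a finite set consisting of $Q_n$ and of primes of degree prime to $n$. A map on $\cG$ is {\sl unramified outside $\Sigma$} if it factors through the Galois group $\cG_\Sigma$ of the maximal extension of $k$ unramified at all places outside $\Sigma$.

\begin{lemma}\label{cocycle}
Let $\theta:\cG\to\pm G\subset\Lambda^*$ be a character unramified outside $\Sigma$, with $\theta(\sigma_\infty)=1$. There is a unique pair $(\alpha,\Phi)$ such that $\alpha\in\zeta+\mathfrak m$, $\Phi$ is a $\theta\alpha^{\deg}$-cocycle unramified outside $\Sigma$, $\Phi(\sigma_\infty)=0$ and $\Phi(\tau)=1$.

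Modulo $\mathfrak m$, $\Phi$ vanishes on inertia at the primes other than $Q_n$. If $\theta(\tau)=-1$ in $\Lambda$, then
\begin{equation}\label{tame}
\theta(\sigma)\alpha^n=1-2\Phi(\sigma).
\end{equation}
\end{lemma}
\begin{proof}
Let $Z$ be the module of $\theta$-cocycles on the image $\overline\cG_\Sigma$ of $\overline\cG$ in $\cG_\Sigma$. Such a cocycle defines a homomorphism to the pro-$2$ group $\Lambda\rtimes(\pm G)$. By (F), $Z$ is free of finite rank over $\Lambda$, and $Z/\mathfrak mZ=\mathrm{Hom}(\overline\cG_\Sigma,\F)$. Evaluation on inertia identifies the latter with the functions of sum zero on the roots of the primes of $\Sigma$.

Define an operator $S$ on $Z$ by $(S\Phi)(x)=\Phi(\sigma_\infty x\sigma_\infty^{-1})$. We have $\cG_\Sigma=\overline\cG_\Sigma\rtimes\overline{\langle\sigma_\infty\rangle}$. So the $\theta\alpha^{\deg}$-cocycles on $\cG_\Sigma$ which vanish at $\sigma_\infty$ correspond to the $\Phi\in Z$ with $S\Phi=\alpha\Phi$.

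On $Z/\mathfrak mZ$, the operator $S$ is induced by the Frobenius permutation of the roots. By the hypothesis on $\Sigma$, $\zeta$ is a simple root of its characteristic polynomial, and the support of an eigenfunction is the set of roots of $Q_n$. By Hensel's lemma, $Z=Z'\oplus Z''$, where $Z'$ is free of rank one, $S$ acts on $Z'$ by an element of $\zeta+\mathfrak m$, and $S-\zeta$ is invertible on $Z''$. This proves everything except (\ref{tame}).

If $\theta(\tau)=-1$, then $\Phi(\tau^2)=0$ and $\Phi(\tau^{q^n})=1$. We obtain (\ref{tame}) by applying $\Phi$ to $\sigma\tau=\tau^{q^n}\sigma$.
\end{proof}

By uniqueness, the pair $(\alpha,\Phi)$ does not change when $\Sigma$ is enlarged. It is also compatible with reduction modulo $2$, with quotients of $G$, and with the maps $\cO[G]\to\cO$ given by the characters of $G$.

\begin{lemma}\label{root}
For $\Lambda=\cO$ and $\theta=\chi_f$, the element $\alpha$ is a root of $H_n$. Hence $t_n(f)=\Tr_{\cO/\Z_2}(\alpha)$.
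\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of prime factors of $f$. On $\overline\cG\cap\ker\chi_f$, the map $\Phi$ is a homomorphism. If $\tau'$ is an inertia generator at a prime of $\Sigma$, then $\Phi(\tau'^2)=0$. So this homomorphism is everywhere unramified. It is non-zero, since $\Phi(\tau\tau')\equiv1\pmod2$ when $\tau'$ lies above $P_1$. It therefore defines a non-zero map $T_2J\to\cO$. Conjugation by $\sigma_\infty\in\ker\chi_f$ induces $\varphi$ on $T_2J$, and it multiplies this map by $\alpha$. So $F_f(\alpha)=0$, and $\alpha\equiv\zeta\pmod2$.
\end{proof}

For $c\in\F_2$, set
$$\cP_c=\{P\in\cP:\ [Q_3(a_P)]=0,\ [Q_5(a_P)]=c\}.$$
By (C), $|\cP_c|\sim q^d/4d$ as $d\to\infty$. Let $3\le m\le r$, and let each of $\cX_1,\dots,\cX_m$ be $\cP_0$ or $\cP_1$. Fix $P_{m+1},\dots,P_r$. Let $P_i,P_i'\in\cX_i$ for $i\le m$, all these primes being distinct. For $\omega\subset\{1,\dots,m\}$, let $f_\omega$ be obtained from $f$ by replacing $P_i$ with $P_i'$ for $i\in\omega$.

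The next lemma is a reciprocity law of the same type as R\'edei's (see \cite{STE}).

\begin{lemma}\label{reciprocity}
Fix $P_i,P_i'$ for $i<m$, and let $\Sigma_0$ consist of these primes and $Q_n$. There is a tame Galois extension $K_n/k$ of degree $O_m(1)$, containing $\F_{q^n}$ and unramified outside $\Sigma_0$, and there is an $\F_2$-valued function $\iota_n$ on the elements of $\Gal(K_n/k)$ of degree prime to $n$, with the following properties.

\noindent(1) For all $P_m,P_m'$ as above and all choices of Frobenius elements,
$$\sum_\omega(-1)^{|\omega|}t_n(f_\omega)\equiv2^{m+1}\big(\iota_n(\Fr_{P_m})+\iota_n(\Fr_{P'_m})\big)\pmod{2^{m+2}}.$$
(2) There is a commutator $c$ of two conjugates of $\tau$ such that $\iota_n(xc)=\iota_n(x)+1$ for all $x$.
\end{lemma}
\begin{proof}
{\sl Step 1: a formula for the sum.} Let $G$ have basis $\gamma_1,\dots,\gamma_m$, and define $\kappa:\cG\to G$ by $\kappa=\prod_i\gamma_i^{\epsilon_{P_iP_i'}}$. By quadratic reciprocity, $\kappa$ is trivial on the decomposition group at $Q_n$. Let $(\alpha,\Phi)$ be attached to $\cO[G]$ and $\theta=\chi_f\kappa$.

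By (\ref{tame}), $(\alpha/\zeta)^n=\pm(1-2\Phi(\sigma))$. Since $n$ is odd, this gives first $\alpha/\zeta\equiv1\pmod2$, and then
$$\alpha\equiv\zeta(\pm1+2\Phi(\sigma))\pmod4.$$
View $\omega$ as the character of $G$ which sends $\gamma_i$ to $-1$ exactly when $i\in\omega$. It sends $\theta$ to $\chi_{f_\omega}$. By Lemma \ref{root}, the sum in (1) is $2^m$ times the trace of the coefficient of $\gamma_1\cdots\gamma_m$ in $\alpha$.

Set $G'=\langle\gamma_1,\dots,\gamma_{m-1}\rangle$ and $\gamma'=\gamma_1\cdots\gamma_{m-1}$. Let $\kappa'$ be the projection of $\kappa$ to $G'$, let $\rho=\kappa'\zeta^{\deg}$, and let $\epsilon=\epsilon_{P_mP_m'}$. For $y\in\F[G']$, with coefficient $y_{\gamma'}$ at $\gamma'$, set $\ell(y)=\Tr_{\F/\F_2}(\zeta y_{\gamma'})$. Write
$$\Phi\equiv\phi+(\gamma_m-1)\psi\pmod2,\qquad\phi,\psi:\cG\to\F[G'].$$
Then
\begin{equation}\label{sum}
\sum_\omega(-1)^{|\omega|}t_n(f_\omega)\equiv2^{m+1}\ell(\psi(\sigma))\pmod{2^{m+2}}.
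\end{equation}
The map $\phi$ is the $\rho$-cocycle attached to $\F[G']$ and $\kappa'$ by Lemma \ref{cocycle}. So it is unramified outside $\Sigma_0$ and independent of $P_m,P_m'$. Likewise $\psi$ is unramified outside $\Sigma_0\cup\{P_m,P_m'\}$. We have $\psi(\tau)=0$ and
$$\psi(xy)=\psi(x)+\rho(x)\psi(y)+\epsilon(x)\rho(x)\phi(y).$$
The last relation says that $\partial\psi=\epsilon\cup\phi$, where $\partial$ is the coboundary.

\smallskip
{\sl Step 2: an auxiliary cochain.} Let $\phi^*$ be the image of $\phi$ under the automorphism of $\F[G']$ which fixes $G'$ and inverts $\zeta$. It is a $\rho^{-1}$-cocycle with $\phi^*(\tau)=1$. We form cup products using the pairing $(y,y')\mapsto\ell(yy')$.

Let $v$ be a prime of degree prime to $n$. The module $\F[G'](\rho^{-1})$ is a successive extension of copies of $\F(\zeta^{-\deg})$. By local duality and the Euler characteristic formula, it has no cohomology over $k_v$. So $\phi^*=\partial b_v$ on a decomposition group at $v$, for a unique $b_v\in\F[G']$.

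It follows that the class of $\phi\cup\phi^*$ in $H^2(\cG,\F_2)=\mathrm{Br}(k)[2]$ vanishes at the primes of $\Sigma_0$ other than $Q_n$. It also vanishes outside $\Sigma_0$, where it is unramified. The sum of its invariants is zero, so it is trivial. Hence there is a continuous $\eta:\cG\to\F_2$ with
\begin{equation}\label{eta}
\eta(xy)=\eta(x)+\eta(y)+\ell\big(\phi(x)\rho(x)^{-1}\phi^*(y)\big).
\end{equation}
On the kernel of $\cG\to\cG_{\Sigma_0}$, the map $\eta$ is a conjugation-invariant homomorphism, ramified at finitely many places. As $\deg Q_n$ is odd, there is a quadratic character with any prescribed finite set of ramified places outside $Q_n$. Adding such a character, we may assume that $\eta$ is unramified outside $\Sigma_0$. We choose $\eta$ independently of $P_m,P_m'$.

\smallskip
{\sl Step 3: reciprocity.} The cochain $z=\psi\cup\phi^*+\epsilon\cup\eta$ is a $2$-cocycle, so the sum of its local invariants is zero. We compute them in $\F_2$.

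Outside $\Sigma_0\cup\{P_m,P_m'\}$, the cocycle $z$ is unramified and its invariant is $0$.

At $Q_n$, the characters $\epsilon$ and $\rho$ are trivial, and $\psi$ is an unramified homomorphism. The invariant is $\ell(\psi(\sigma)\phi^*(\tau))=\ell(\psi(\sigma))$.

At each remaining prime $v$, we have $\partial(\psi\cup b_v)=\epsilon\cup\phi\cup b_v+\psi\cup\phi^*$. So $z$ is locally cohomologous to $\epsilon\cup\eta_v$, where $\eta_v=\eta+\phi\cup b_v$ is a local character. There are two cases.

\noindent - Let $v\in\Sigma_0\setminus\{Q_n\}$. Set $\delta_v=1$ if $\eta_v$ is ramified and $\delta_v=0$ otherwise; this does not depend on $P_m,P_m'$. Since $\epsilon$ is unramified at $v$, the invariant is
$$\delta_v\epsilon(\Fr_v)=\delta_v\big(\epsilon_v(\Fr_{P_m})+\epsilon_v(\Fr_{P_m'})\big).$$
- Let $v=P_m$ or $P_m'$. Then $\epsilon$ is ramified and $\eta_v$ is not. The invariant is $\eta_v(x)$ with $x=\Fr_v$, and $b_v=(\rho(x)^{-1}-1)^{-1}\phi^*(x)$.

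By (\ref{sum}), assertion (1) therefore holds with
$$\iota_n(x)=\eta(x)+\ell\Big(\frac{\phi(x)\phi^*(x)}{1-\rho(x)}\Big)+\sum_{v\in\Sigma_0\setminus\{Q_n\}}\delta_v\epsilon_v(x).$$
The cocycle relations and (\ref{eta}) show that $(\rho,\phi,\phi^*,\eta,(\epsilon_v)_v)$ is a homomorphism from $\cG_{\Sigma_0}$ to a group of order $O_m(1)$. The image of $\overline\cG$ is a $2$-group. We take for $K_n$ the fixed field of the kernel.

\smallskip
{\sl Step 4: the commutator.} The primes $P_i,P_i'$ are distinct, so $\kappa'(\overline\cG)=G'$. Choose $s\in\cG$ with $\rho(s)=\gamma'\zeta$. Set $\tau'=s\tau s^{-1}$ and $c=\tau\tau'\tau^{-1}\tau'^{-1}$. Then $\phi(\tau')=\rho(s)$ and $\phi^*(\tau')=\rho(s)^{-1}$. Both $\tau$ and $\tau'$ lie in $\ker\rho$, on which $\phi$ and $\phi^*$ are homomorphisms. So $\rho(c)=1$ and $\phi(c)=\phi^*(c)=\epsilon_v(c)=0$. Applying (\ref{eta}) to $\tau\tau'=c\tau'\tau$, we get
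$$\eta(c)=\ell\big(\rho(s)+\rho(s)^{-1}\big)=\Tr_{\F/\F_2}(\zeta^2+1)=1,$$
both for $n=3$ and for $n=5$. Thus $\iota_n(xc)=\iota_n(x)+\eta(c)=\iota_n(x)+1$.
\end{proof}

\begin{proposition}\label{cancel}
Assume that $3\le m\le r\le d$ and that $d$ is large. Let $\cC\subset\cX_1\times\cdots\times\cX_m$ be defined by conditions which each involve at most two coordinates, and suppose that $P_1,\dots,P_r$ are distinct on $\cC$. Let $\xi:\Z_2\to\mathbb C^*$ be a character of order $2^{m+2}$. Then, for every non-empty $I\subset\{3,5\}$,
$$\sum_{(P_1,\dots,P_m)\in\cC}\xi(t_I(f))\ll_m q^{-d/2^{m+1}}\prod_{i=1}^m|\cX_i|.$$
\end{proposition}
\begin{proof}
Let $A$ be the sum divided by $\prod|\cX_i|$. As $m\ge3$, the indicator function of $\cC$ is a product of $m$ functions bounded by $1$, the $i$th of which does not depend on $P_i$. Apply the Cauchy--Schwarz inequality once for each $i$, doubling the variable $P_i$ and discarding the $i$th function. This bounds $|A|^{2^m}$ by the mean, over all $P_i,P_i'\in\cX_i$, of
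$$\xi\Big(\sum_\omega(-1)^{|\omega|}t_I(f_\omega)\Big).$$
Here a term with a repeated prime is to be read as some number of modulus at most $1$. Such terms form a proportion $O_m(d^2q^{-d})$ of the total.

Fix distinct $P_i,P_i'$ for $i<m$, and set $\iota=\sum_{n\in I}\iota_n$. Since $\xi(2^{m+1})=-1$, Lemma \ref{reciprocity} shows that the mean over $P_m,P_m'$ is
$$\Big(\frac1{|\cX_m|}\sum_P(-1)^{\iota(\Fr_P)}\Big)^2+O_m(d^2q^{-d}),$$
where $P$ runs over the primes of $\cX_m$ other than those already fixed.

Let $K=K_3K_5(\sqrt{Q_3},\sqrt{Q_5})$. Its degree is $O_m(1)$. It is tame, so its genus is $O_m(d)$. On the elements of $\Gal(K/k)$ of degree $d$, let $w$ be $(-1)^\iota$ times the indicator function of the two quadratic conditions which define $\cX_m$. Choose $n\in I$, and let $c$ be the commutator attached to $n$. It acts trivially on the constants and on $\sqrt{Q_3},\sqrt{Q_5}$. It also acts trivially on $K_{n'}$ for $n'\ne n$, because $K_{n'}$ is unramified at $Q_n$. So $w(xc)=-w(x)$, and $w$ has mean zero.

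By Lemma \ref{reciprocity}(1), $w(\Fr_P)$ does not depend on the choice of $\Fr_P$. We may therefore replace $w$ by its average over conjugacy classes and apply (C). The sum over $P$ is $O_m(dq^{d/2})$. Hence $|A|^{2^m}\ll_m d^4q^{-d}\ll q^{-d/2}$.
\end{proof}

\section{Curves with Maximal Galois Group}

\begin{lemma}\label{bilinear}
Let $\cY,\cY'\subset\cP$ and $b\in B$. The number of $(P,P')\in\cY\times\cY'$ with $P\ne P'$ and $\langle P,P'\rangle=b$ is
$$\tfrac1{16}|\cY||\cY'|+O(d^{1/2}q^{7d/4}).$$
\end{lemma}
\begin{proof}
A non-trivial additive character of $B$ corresponds to a non-empty subset $L$ of $\Z/4\Z$. Its value at $\langle P,P'\rangle$ is $\lambda(h_P(a_{P'}))$, where $h_P$ is the product of the $T-a_P^{q^l}$ over the $l\in\Z/d\Z$ whose class lies in $L$. The $h_P$ are squarefree, non-constant and pairwise coprime. By the Cauchy--Schwarz inequality and (W),
$$\Big|\sum_{P'\in\cY'}\sum_{P\in\cY}\lambda(h_P(a_{P'}))\Big|^2\le q^d\sum_{a\in\F_{q^d}}\Big|\sum_{P\in\cY}\lambda(h_P(a))\Big|^2\le q^d\big(q^{2d}+2d\,q^{5d/2}\big).$$
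The pairs with $P=P'$ contribute $O(q^d)$. We conclude by orthogonality of characters.
\end{proof}

We can now combine the three previous sections.

\begin{theorem}\label{main}
For every odd prime power $q$ there is a constant $c_q$ with the following property. Let $e$ be a power of $2$ and let $r$ be odd, with $c_q\le r\le e/c_q$. Set $g=re+3$, and assume that $g\equiv2\pmod3$. Then there are at least
$$\frac{q^{2g-6}}{8^{r^2}g^r}$$
monic squarefree $f\in\F_q[T]$ of degree $2g+2$, and in particular at least one, such that $\Gamma_f=W_{2g}$.
\end{theorem}
\begin{proof}
Fix $m$ with $2^m\ge48(12\sqrt q+1)$. Taking $c_q$ large, we may assume that $r\ge\max(m,8)$, that $d=2e$ is as large as we like, and that
$$32^{rm}\le q^{d/2^{m+2}}.$$
In particular $32^r\le q^{d/20}$.

Let $M^0$ be given by Lemma \ref{matrix}. For $1\le i\le r$, set $\cX_i=\cP_c$, where $c$ is the sum of the $i$th row of $M^0$. Let $s_i$ be the most frequent value of $s$ on $\cX_i$, and let $\cY_i\subset\cX_i$ be the set where it is taken. Then
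$$|\cY_i|\ge|\cX_i|/4\ge q^d/20d.$$
Let $M$ be the good matrix attached to $s_1,\dots,s_r$. Call a tuple of distinct primes $P_i\in\cY_i$ {\sl adapted} if $\langle P_i,P_j\rangle=M_{ij}$ for all $i\ne j$. The R\'edei matrix of an adapted tuple is $M$.

We choose $P_r,P_{r-1},\dots,P_1$ in this order. Once $j$ primes are chosen, a {\sl candidate} for an index $i\le r-j$ is an element of $\cY_i$ which is distinct from these primes and has the prescribed symbols with them. We require that each such index has at least $32^{-j}|\cY_i|$ candidates. This number is at least $q^{9d/10}$.

Suppose that the requirement holds after $j$ choices. Let $i<r-j$, and let $\cY'$ be the set of candidates for $i$. Let $\cY$ be the set of candidates for $r-j$ whose choice would leave fewer than $|\cY'|/32$ candidates for $i$. Lemma \ref{bilinear} gives $|\cY||\cY'|\ll d^{1/2}q^{7d/4}$, so $|\cY|\ll d^{1/2}q^{17d/20}$. Summing over $i$, we see that at least half of the candidates for $r-j$ preserve the requirement. There are thus at least
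\begin{equation}\label{choices}
\tfrac12\,32^{-j}|\cY_{r-j}|
\end{equation}
possible choices at this step.

Choose $P_r,\dots,P_{m+1}$ in this way. Let $\cC$ be the set of all $(P_1,\dots,P_m)$ which complete them to an adapted tuple. It is defined by conditions on at most two coordinates. By (\ref{choices}),
$$|\cC|\ge32^{-rm}\prod_{i\le m}|\cX_i|\ge q^{-d/2^{m+2}}\prod_{i\le m}|\cX_i|.$$
Let $\xi$ be a character of $\Z_2$ of order $2^{l+2}$, with $3\le l\le m$. Apply Proposition \ref{cancel} with $l$ in place of $m$, for each choice of $P_{l+1},\dots,P_m$. Summing over these choices, we get
$$\sum_{\cC}\xi(t_I(f))\ll q^{-d/2^{m+2}}|\cC|.$$
This covers all but $16$ of the characters of $\Z_2/2^{m+2}\Z_2$. So $t_I(f)$ takes any given value on at most $(2^{2-m}+O(q^{-d/2^{m+2}}))|\cC|$ elements of $\cC$.

There are three sets $I$, and at most $12\sqrt q+1$ integers of absolute value at most $6\sqrt q$. By the choice of $m$, the last hypothesis of Proposition \ref{criterion} fails on at most $(\frac14+O(q^{-d/2^{m+2}}))|\cC|$ elements. Hence $\Gamma_f=W_{2g}$ for at least half of the elements of $\cC$.

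By (\ref{choices}), the total number of ordered tuples with $\Gamma_f=W_{2g}$ is at least
$$\frac12\Big(\frac{q^d}{40d}\Big)^r32^{-r(r-1)/2}.$$
Each $f$ comes from at most $r!\le r^r$ tuples. Since $rd=2g-6$ and $r\ge8$, the stated bound follows.
\end{proof}

The theorem provides $\gg\sqrt x$ genera up to $x$, for $x$ large: take $e$ of size about $\sqrt x$ and let $r$ vary in one class modulo $6$. If instead we fix $r\ge c_q$ prime to $6$, we get infinitely many $g$ for which a proportion $\gg_r g^{-r}$ of the monic squarefree $f$ of degree $2g+2$ have $\Gamma_f=W_{2g}$.

\section{Linear Independence of Zeros}

The passage from Galois groups to independence follows Kowalski (\cite{KO2}, section 2).

\begin{corollary}\label{LI}
Let $q$ be odd. There is an infinite sequence of hyperelliptic curves $C_j$ over $\F_q$, of genera $g_1<g_2<\cdots$, with the following property. Write the Frobenius eigenvalues of $C_j$ as $\sqrt q\exp(\pm i\vartheta_{j,l})$, with $1\le l\le g_j$ and $0\le\vartheta_{j,l}\le\pi$. Then $\pi$ and all the $\vartheta_{j,l}$ are linearly independent over $\Q$.
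\end{corollary}
\begin{proof}
Take curves of distinct genera given by Theorem \ref{main}. Consider the linear map
$$\bigoplus_j\Q^{g_j}\to\overline\Q^{\,*}\otimes\Q$$
which sends the basis vectors to the numbers $\exp(2i\vartheta_{j,l})=\alpha_{j,l}^2/q$. It commutes with $\Gal(\overline\Q/\Q)$, acting on $\Q^{g_j}$ through the signed permutations of $W_{2g_j}$. These representations are irreducible and have distinct dimensions. So the kernel is the sum of some of them. If it contained $\Q^{g_j}$, every $\alpha_{j,l}/\sqrt q$ would be a root of unity, and $W_{2g_j}$ would be abelian. The map is therefore injective.
\end{proof}

In particular, each of these Jacobians has maximal angle rank, and each of the corresponding quadratic characters satisfies the independence hypothesis used by Cha \cite{CHA} in the study of Chebyshev's bias.

Our method does not reach all large genera: those of Theorem \ref{main} have density zero. It also does not apply in characteristic $2$. We expect, but do not prove, that $\Gamma_f=W_{2g}$ for almost all $f$ when $q$ is fixed and $g$ tends to infinity.

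\end{document}
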